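\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\def \al{\alpha}
\def \C{{\mathbb C}}
\def \CA{{\cal A}}
\def \CC{{\cal C}}
\def \CE{{\cal E}}
\def \coker{\operatorname{coker}}
\def \e{\emph}
\def \Ext{\operatorname{Ext}}
\def \F{{\mathbb F}}
\def \Ga{\Gamma}
\def \ga{\gamma}
\def \Hom{\operatorname{Hom}}
\def \im{\operatorname{im}}
\def \La{\Lambda}
\def \N{{\mathbb N}}
\def \ph{\varphi}
\def \Z{{\mathbb Z}}
\renewcommand{\sp}[1]{\left\langle #1\right\rangle}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1 & #2 \\ #3 & #4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\pagestyle{myheadings} \markright{UNDECIDABILITY OF STABILIZER PHASES}

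\title{Undecidability of stabilizer phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
No algorithm decides whether two translation-invariant topological stabilizer codes in dimension six or higher lie in the same phase.
This holds for every notion of phase between equivalence under translation-invariant Clifford circuits and equivalence under arbitrary quasi-local automorphisms.

\section*{Introduction}

In \cite{Haah}, Haah translated translation-invariant Pauli stabilizer codes into commutative algebra and set up the problem of classifying them up to ancillas, coarse-graining and Clifford transformations.
In dimension two, every topological code on qudits of prime dimension is a stack of toric codes \cite{Bombin,Haah2}, and the number of copies can be computed \cite{LXIC}.
From dimension three on there are fractons, and the problem has remained open.
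There is a procedure which sorts three-dimensional codes into coarse types \cite{DKCW}.
There are homological invariants in every dimension, whose completeness is raised as a problem in \cite{RY}, and there are classification theorems for special families \cite{LW,Song}.

Here we show that the general problem has no algorithmic solution.
For every prime qudit dimension and every lattice dimension $D\ge 6$ we construct a topological CSS code such that it is undecidable whether a given code lies in its phase, see Theorem \ref{main}.
If a certain machine halts, the two codes differ by a translation-invariant circuit of controlled-NOT gates.
If it does not, no quasi-local automorphism relates their ground states, whether or not it is Clifford or respects any translation.
In particular, no family of computable invariants is complete.
The dimensions three, four and five are left open.

For general lattice Hamiltonians, the spectral gap and the phase diagram are known to be uncomputable \cite{CPW,BCW}.
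Those proofs rest on aperiodic tilings, which cannot be enforced by linear constraints, see \cite{BK}.
Our Hamiltonians are gapped and exactly solvable, and the computation is placed in the unit group of a noncommutative ring.
It is then stored in the fusion rules of charges which move along different lines, in such a way that it can be recovered without the help of translations.
Section \ref{relation} compares the result with the known classification theorems.

{\small
\tableofcontents
}

\section{Codes}
\subsection{Definition}
We fix a prime $p$ and write $k=\F_p$ and $\zeta=e^{2\pi i/p}$.
Let
$$
R=k[u_1^{\pm1},\dots,u_D^{\pm1}]
$$
be the group ring of $\Z^D$, with monomials $u^g$ and the involution $f\mapsto\bar f$ given by $u^g\mapsto u^{-g}$.
The free module $R^q$ has the $k$-basis $(u^ge_i)$, and we say that $u^ge_i$ is \e{located} at $g$.
Let $\sp{\cdot,\cdot}$ be the $k$-bilinear form for which this basis is orthonormal.
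The adjoint of a matrix $\sigma$ over $R$ is $\sigma^\dagger=\bar\sigma^t$.
We write $|g|$ for the $\ell^1$-norm and $B(g,r)$ for the closed ball in $\Z^D$.

To each basis vector of $R^q$ we attach a qudit $\C^p$.
Let $\CA$ be the $C^*$-algebra generated by the operators on finitely many qudits, and let $\CA(g,r)$ be the subalgebra belonging to $B(g,r)$.
For $a,b\in R^q$ one has the products of shift and clock operators $X(a)$ and $Z(b)$, which satisfy
$$
Z(b)X(a)=\zeta^{\sp{a,b}}X(a)Z(b).
$$
The operators $X(a)Z(b)$ with $a,b$ supported in $B(g,r)$ span $\CA(g,r)$.

\begin{definition}
A \e{code} is a pair of $R$-linear maps $\sigma_X:R^m\to R^q$ and $\sigma_Z:R^l\to R^q$ such that
$$
\im\sigma_X=\ker\sigma_Z^\dagger,\qquad \im\sigma_Z=\ker\sigma_X^\dagger.
$$
Its \e{checks} are the commuting operators $X(\sigma_Xe)$ and $Z(\sigma_Ze)$, where $e$ runs through the $k$-bases of $R^m$ and $R^l$ respectively.
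A check is located where $e$ is.
\end{definition}

So for us a code is a translation-invariant CSS code which satisfies the topological order condition of \cite{Haah}.
Undecidability for this class implies undecidability for all stabilizer codes.

\begin{definition}
A \e{syndrome} is an element $s=(s_X,s_Z)$ of $R^m\oplus R^l$ with $s_X\perp\ker\sigma_X$ and $s_Z\perp\ker\sigma_Z$.
We view it as a finitely supported $k$-valued function on the family of checks.
The \e{charge module} $Q$ is the module of syndromes modulo $\im\sigma_X^\dagger\oplus\im\sigma_Z^\dagger$.
We write $[s]$ for the class of $s$.
\end{definition}

This is the module of point charges of \cite{Haah,RY}.
Up to the involution it equals $\Ext^1_R(\coker\sigma_X\oplus\coker\sigma_Z,R)$, so it is a finitely generated torsion module.

\subsection{States}
The following facts are standard. We include the proofs, as we need the uniformity in part (c).

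\begin{lemma}\label{states}
\begin{enumerate}[\rm (a)]
\item For every syndrome $s$ there is a unique state $\omega_s$ on $\CA$ with $\omega_s(C)=\zeta^{s(C)}$ for all checks $C$. It is pure.
\item The GNS space of $\omega_s$ is spanned by joint eigenvectors of the checks, and their eigenvalues are given exactly by the syndromes in the class $[s]$.
The representations of $\omega_s$ and $\omega_t$ are equivalent if and only if $[s]=[t]$.
\item There is $c\in\N$ such that for all $g$ and $r$ the restriction of $\omega_s$ to $\CA(g,r)$ depends only on the restriction of $s$ to $B(g,r+c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For finitely many checks, the product of the required spectral projections is an average of operators
$\zeta^{-\sp{s_X,a}-\sp{s_Z,b}}X(\sigma_Xa)Z(\sigma_Zb)$.
Each of these is traceless or equal to $1$, and the latter case occurs.
So the product is non-zero, and $\omega_s$ exists by compactness.
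Any state with the required values is invariant under conjugation by the checks.
It therefore vanishes on every Pauli operator which fails to commute with some check.
By the definition of a code, the remaining ones are covered by the formula
\begin{equation}\label{eqstate}
\omega_s\big(X(\sigma_Xa)Z(\sigma_Zb)\big)=\zeta^{\sp{s_X,a}+\sp{s_Z,b}}.
\end{equation}
This gives uniqueness.
Purity follows, as roots of unity are extreme points of the unit disk.

(b) Let $\Omega$ be the cyclic vector. The vectors $X(a)Z(b)\Omega$ span a dense subspace and are joint eigenvectors with syndrome $s+(-\sigma_X^\dagger b,\sigma_Z^\dagger a)$.
The second assertion follows from this and (a).

(c) Filter $R$ by the degree $\deg u^g=|g|$.
The associated graded ring is finitely generated, hence noetherian.
Let $\sigma$ be $\sigma_X$ or $\sigma_Z$ and choose finitely many elements $\sigma a_i$ whose leading terms generate the graded module of $\im\sigma\subset R^q$.
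By induction on $r$, an element of $\im\sigma$ of degree $\le r$ is of the form $\sigma(\sum_if_ia_i)$ with $\deg f_i\le r$.
Let $c$ be a bound for the degrees of the $a_i$, translate by $g$, and use (\ref{eqstate}).
\end{proof}

We call $\omega_0$ the \e{ground state} of the code.

\subsection{Equivalence}
To add an \e{ancilla} means to add one qudit at each site, with its clock operator or its shift operator as a new check.
The result is a code with the same charge module.

\begin{definition}
Two codes are \e{circuit equivalent}, if after adding ancillas and renumbering the qudits of a site, a translation-invariant finite-depth circuit of controlled-NOT gates maps the group generated by the checks of the one onto that of the other.
\end{definition}

\begin{definition}
Let $\al:\CA'\to\CA$ be a $*$-isomorphism between the algebras of two systems of qudits on $\Z^D$.
Let $\delta_\rho(r)$ be the supremum of the distances from $\al(a)$ to $\CA(g,r)$, taken over all $g$ and all $a\in\CA'(g,\rho)$ of norm $\le 1$.
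We call $\al$ \e{quasi-local}, if
$$
\sum_{r=1}^\infty r^{D-1}\delta_\rho(r)<\infty\qquad\text{for every }\rho,
$$
and the same holds for $\al^{-1}$.
Two codes are \e{quasi-locally equivalent}, if after adding ancillas there is a quasi-local $\al$ with $\omega_0\circ\al=\omega_0'$.
\end{definition}

No translation invariance is asked of $\al$.
Finite-depth circuits of arbitrary local gates and quantum cellular automata are quasi-local, and so is the spectral flow along a smooth path of uniformly gapped local Hamiltonians \cite{BMNS}.
Coarse-graining, i.e., the passage to a subgroup of finite index in $\Z^D$, only regroups the qudits.
So the usual notions of phase, among them the equivalence of \cite{Haah}, lie between the two just defined.

\begin{theorem}\label{main}
Let $p$ be a prime and $D\ge 6$.
There are a recursively enumerable, undecidable set $H\subset\N$, a code $\CC_\infty$ and a computable sequence of codes $(\CC_n)_{n\in\N}$ with the following properties.
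\begin{enumerate}[\rm (a)]
\item If $n\in H$, then $\CC_n$ and $\CC_\infty$ are circuit equivalent.
\item If $n\notin H$, then $\CC_n$ and $\CC_\infty$ are not quasi-locally equivalent.
\end{enumerate}
Hence every relation on codes which is implied by circuit equivalence and implies quasi-local equivalence is undecidable.
\end{theorem}

The proof will be completed in Section \ref{end}.

\begin{corollary}
Let $D\ge 6$ and let $I(\CC,m)\in\N$ be a computable function of a code $\CC$ and a number $m$, which takes equal values on circuit equivalent codes.
Then there are two codes $\CC,\CC'$ which are not quasi-locally equivalent, but satisfy $I(\CC,m)=I(\CC',m)$ for all $m$.
\end{corollary}

\begin{proof}
The set of $n$ with $I(\CC_n,m)\ne I(\CC_\infty,m)$ for some $m$ is recursively enumerable and is contained in the complement of $H$, which is not recursively enumerable.
\end{proof}

\subsection{The code of a module}
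Let $M$ be a finitely generated $R$-module which is annihilated by two coprime non-zero elements of $R$.
Then $\Hom_R(M,R)=\Ext^1_R(M,R)=0$.
Choose an exact sequence
$$
F_2\stackrel{\partial_2}\longrightarrow F_1\stackrel{\partial_1}\longrightarrow F_0\longrightarrow M\longrightarrow 0
$$
with free modules $F_i$ of finite rank, and set $\sigma_X=\partial_2$ and $\sigma_Z=\partial_1^\dagger$.
We call this pair a \e{code of $M$}.
Codes are obtained from resolutions in this way in \cite{LW,Song}, where statements of the type of (b) below also appear.
The argument is Fitting's comparison of presentations \cite{Fitting}.

\begin{lemma}\label{codeof}
\begin{enumerate}[\rm (a)]
\item A code of $M$ is a code. Its charge module is $M\oplus M^*$, where $M^*$ is annihilated by $\bar f$ whenever $f$ annihilates $M$.
\item Any two codes of isomorphic modules are circuit equivalent.
\end{enumerate}
\end{lemma}

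\begin{proof}
(a) We have $\im\partial_2=\ker\partial_1$ by exactness and $\im\partial_1^\dagger=\ker\partial_2^\dagger$ by the vanishing of $\Ext^1$.
As $\partial_1^\dagger$ is injective, the $Z$-part of the charge module is $F_0/\im\partial_1=M$.
The $X$-part $M^*$ is $\Ext^2_R(M,R)$, twisted by the involution.

(b) Let $F_\bullet$ and $F_\bullet'$ be two such sequences for $M$, and let $K=\ker\partial_1$ and $K'=\ker\partial_1'$.
The checks of the first code generate the group of all $X(a)Z(b)$ with $a\in K$ and $b\perp K$, so this group is determined by $K$.
Let $\Omega$ be the kernel of $F_0\oplus F_0'\to M$ and let $\lambda:F_0'\to F_0$ be a lift of $F_0'\to M$.
The map
$$
\ph:G=F_1\oplus F_0'\to\Omega,\qquad (a,b)\mapsto(\partial_1a-\lambda b,\ b)
$$
is surjective with kernel $K\oplus 0$.
Likewise one has a surjection $\ph':G'=F_1'\oplus F_0\to\Omega$ with kernel $K'\oplus0$.
Choose $\beta:G'\to G$ and $\beta':G\to G'$ with $\ph\beta=\ph'$ and $\ph'\beta'=\ph$.
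On $G\oplus G'$ we get
$$
(\ph,0)\smat 1\beta01=(\ph,\ph')=(0,\ph')\smat 10{\beta'}1.
$$
So $\smat 10{\beta'}1\smat 1{-\beta}01$ maps $(K\oplus0)\oplus G'$ onto $G\oplus(K'\oplus 0)$.
These two submodules belong to the two codes with ancillas added.
Each of the two matrices is a product of elementary matrices with a monomial off-diagonal entry, and such a matrix is a translation-invariant layer of controlled-NOT gates.
\end{proof}

\section{Charges}
\subsection{Controlled maps}
A quasi-local isomorphism need not respect translations, so it cannot be expected to preserve the module structure of $Q$.
In this section we determine a weaker structure which it does preserve.

\begin{definition}
A $k$-linear map $\Phi:Q\to Q'$ between $R$-modules is called \e{controlled}, if for every $m\in Q$ the set
$$
\{u^{-g}\Phi(u^gm):g\in\Z^D\}
$$
is finite.
A \e{controlled isomorphism} is a controlled map with a controlled inverse.
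\end{definition}

\begin{example}
Every $R$-linear map is controlled, but so is every $k$-linear map between finite modules.
So a controlled isomorphism can forget the module structure entirely.
\end{example}

\begin{theorem}\label{invariance}
If two codes are quasi-locally equivalent, then there is a controlled isomorphism between their charge modules.
\end{theorem}

\begin{proof}
Let $\CC,\CC'$ be the codes with the ancillas added, and let $\omega_0\circ\al=\omega_0'$.
Let $c$ be the constant of Lemma \ref{states} for $\CC$.
If two syndromes $s,t$ of $\CC$ agree on $B(g,r+c)$, then
\begin{equation}\label{eqclose}
|\omega_s(\al(a))-\omega_t(\al(a))|\le 2\delta_\rho(r)\,\|a\|\qquad\text{for all }a\in\CA'(g,\rho).
\end{equation}
Let $\mu_s$ be the joint spectral distribution of the checks of $\CC'$ in the pure state $\omega_s\circ\al$.
It is a probability measure on the set of all $k$-valued functions on these checks, which we call \e{outcomes}.

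Fix $\rho$ such that the checks of $\CC'$ located at $g$ lie in $\CA'(g,\rho)$.
Put $\epsilon(d)=2\delta_\rho(d-c)$ for $d\ge c$ and $\epsilon(d)=1$ for $d<c$.
Suppose that $s$ is supported in the union of the balls $B(g_i,r_0)$ for $i=1,\dots,K$.
By (\ref{eqclose}) with $t=0$, the probability that the outcome is non-zero at a given site $g$ is at most $\sum_i\epsilon(|g-g_i|-r_0-1)$.
The sum of $\epsilon(|g|-r_0-1)$ over $\Z^D$ converges.
So for all $r_0$ and $\eta>0$ there is $r=r(r_0,\eta)$, independent of $s$ and the $g_i$, such that
\begin{equation}\label{eqsupp}
\mu_s\Big(\text{the outcome is supported in }\bigcup_iB(g_i,r)\Big)\ge1-K\eta.
\end{equation}

We first construct the map.
Apply (\ref{eqsupp}) with $K=1$ and $\eta=\frac12$.
It shows that $\mu_s$ has an atom $s'$ supported in $B(g_1,r)$.
So the GNS space of $\omega_s\circ\al$ contains a joint eigenvector with eigenvalues given by $s'$.
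The relations among the checks force $s'$ to be a syndrome, and the state of the eigenvector is $\omega'_{s'}$.
As the representation is irreducible, it is the one of $\omega'_{s'}$.
By Lemma \ref{states} (b), the class $[s']$ depends only on $[s]$, and $\mu_s$ is concentrated on this class.
We set $\Phi[s]=[s']$.
The same construction for $\al^{-1}$ gives the inverse map.
If $s$ is supported in $B(0,r_0)$, then for every $g$ the class $u^{-g}\Phi[u^gs]$ has a representative supported in $B(0,r)$, and there are only finitely many of those.
The same holds for $\Phi^{-1}$, so it remains to show that $\Phi$ is additive.

We next show additivity for distant charges.
Given $r_0$ and $K$, we claim that
\begin{equation}\label{eqfar}
\Phi[s_1+\dots+s_K]=\Phi[s_1]+\dots+\Phi[s_K],
\end{equation}
whenever each $s_i$ is a syndrome supported in $B(g_i,r_0)$ and the mutual distances of the $g_i$ exceed a bound which depends only on $r_0$ and $K$.
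Let $s=\sum_is_i$, $\eta=\frac1{4K}$ and $r=r(r_0,\eta)$.
Let $\CE_i$ be the event that the restriction of the outcome to $B(g_i,r)$ is a syndrome of class $\Phi[s_i]$.
By (\ref{eqsupp}) we have $\mu_{s_i}(\CE_i)\ge1-\eta$.
The event $\CE_i$ is given by a projection in $\CA'(g_i,r+\rho)$, and $\delta_{r+\rho}$ tends to zero.
So for large distances, the balls $B(g_i,r)$ are disjoint and (\ref{eqclose}) gives $\mu_s(\CE_i)\ge1-2\eta$.
With $\mu_s$-probability at least $1-3K\eta>0$, all $\CE_i$ occur and the outcome is supported in the union of the balls.
Such an outcome has class $\sum_i\Phi[s_i]$, whence (\ref{eqfar}).

Finally we separate arbitrary charges by means of the fractal operators of \cite{Haah}.
As $Q$ is a finitely generated torsion module, it is annihilated by an element $1-\sum_{a\in S}c_au^a$, where $S\subset\Z^D$ is finite and $0\notin S$.
For every power $\nu$ of $p$ and every $m\in Q$ it follows that $m=\sum_{a\in S}c_au^{\nu a}m$.
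Let $m,m'\in Q$.
For large $\nu$ the points $\nu a$ and $\nu^2a$ with $a\in S$ are far apart, and three applications of (\ref{eqfar}) give
$$
\Phi(m+m')=\sum_{a\in S}\Phi(c_au^{\nu a}m)+\sum_{a\in S}\Phi(c_au^{\nu^2a}m')=\Phi(m)+\Phi(m').
$$
The theorem follows.
\end{proof}

\subsection{Half-spaces}
The next notion is a variant of the invariant of Bieri and Strebel \cite{BS}.
It singles out the charges which can be pushed to infinity inside a given half-space.

\begin{definition}
Let $w\in\Z^D$. We call $w\cdot g$ the \e{weight} of the monomial $u^g$.
For an $R$-module $Q$ let $Q^w$ be the set of all $m\in Q$ for which there is a finite set $E\subset Q$ such that for every $d\in\N$ the element $m$ lies in the $k$-span of
$$
\{u^ge:\ e\in E,\ w\cdot g\ge d\}.
$$
It is a submodule of $Q$.
\end{definition}

\begin{lemma}\label{half}
\begin{enumerate}[\rm (a)]
\item A controlled map $Q\to Q'$ sends $Q^w$ into $(Q')^w$.
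\item If $m\in Q$ is annihilated by an element of $R$ which has a unique monomial of least weight, then $m\in Q^w$.
\item Let $\ph:R\to L$ be a homomorphism to a field with a real valuation $v$ such that $v(\ph(u^g))=w\cdot g$ for all $g$.
Then $Q^w=0$ for every $R$-submodule $Q$ of $L^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) replace $E$ by the finite set of all $u^{-g}\Phi(u^ge)$ with $e\in E$.
In (b) we have $m=fm$, where all monomials of $f$ have positive weight.
So $m=f^dm$ and we can take $E=\{m\}$.
In (c), the coordinates of an element of $Q^w$ have valuation at least $d-C$ for every $d$, where $C$ depends only on $E$. So they vanish.
\end{proof}

\section{Orders}
\subsection{Counter machines}
We use Minsky's theorem \cite[Chapter 14]{Minsky}: there is a deterministic machine with two counters, for which it is undecidable whether it halts when started with given counter values.
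Apart from the halting state, it has a finite set $\Theta$ of states, which contains the initial state $\theta_0$.
In each of these it either increments a counter, or tests a counter and decrements it if it is positive.

As in \cite{Minsky}, we encode the counter values $(i_1,i_2)$ by the number $2^{i_1}3^{i_2}$.
Then the instructions become multiplications and conditional divisions by $2$ or $3$, and they make sense for all pairs $(\theta,m)\in\Theta\times\N$, where $0\in\N$.
So the machine is given by finitely many \e{rules} of the form
$$
\rho:\qquad(\theta,\ \kappa i+r)\ \mapsto\ (\theta',\ \kappa'i+r'),\qquad i\in\N,
$$
with $\kappa,\kappa'\ge1$ and $r,r'\ge 0$, such that each element of $\Theta\times\N$ occurs exactly once on the left.
Let $H$ be the set of all $n$ such that the machine halts when started at $(\theta_0,n)$.
It is recursively enumerable and undecidable.

Let $V$ be the free $k[x,y]$-module with the following basis $I$, whose elements come in three types.
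For each $\theta\in\Theta$ there is a vector $e_\theta$ of \e{type $0$}.
For each rule $\rho$ there are two vectors $a_\rho,a'_\rho$ of \e{type $x$} and one vector $a''_\rho$ of \e{type $y$}.
For the halting state we set $e_\theta=0$.
Put
$$
v_\rho=a_\rho-x^re_\theta,\qquad v'_\rho=a'_\rho+x^{r'}e_{\theta'},
$$
and let $W\subset V$ be the submodule generated by all
$$
a''_\rho-v_\rho-v'_\rho,\qquad(y-1-x^\kappa)v_\rho,\qquad(y-1-x^{\kappa'})v'_\rho.
$$
Let $V_0\subset V$ be the $k$-subspace
$$
V_0=\bigoplus_\rho\big(k[x]a_\rho\oplus k[x]a'_\rho\oplus k[y]a''_\rho\big).
$$
Finally set $b_n=x^ne_{\theta_0}$ for $n\in\N$ and $b_\infty=0$.

\begin{lemma}\label{machine}
\begin{enumerate}[\rm (a)]
\item Multiplication by $x(x+y)$ is injective on $V/W$.
\item For $n\in\N$ one has $b_n\in V_0+W$ if and only if $n\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The quotient $V/W$ is the direct sum of the free module on the $e_\theta$ and the cyclic modules
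$k[x,y]/(y-1-x^\kappa)$ and $k[x,y]/(y-1-x^{\kappa'})$ generated by the $v_\rho$ and $v'_\rho$.
The latter are isomorphic to $k[x]$, and $x+y$ acts by a polynomial with constant term $1$.

(b) An element $\sum_\rho(f_\rho a_\rho+f'_\rho a'_\rho+f''_\rho a''_\rho)$ of $V_0$ has vanishing components in the cyclic summands if and only if
$$
f_\rho=G_\rho(x^\kappa)\quad\text{and}\quad f'_\rho=G_\rho(x^{\kappa'}),\qquad\text{where } G_\rho(X)=-f''_\rho(1+X).
$$
Its component in the free summand is $\sum_\rho(f_\rho x^re_\theta-f'_\rho x^{r'}e_{\theta'})$.
So $b_n\in V_0+W$ if and only if $b_n$ lies in the $k$-span of the differences $x^me_\theta-x^{m'}e_{\theta'}$, where $(\theta,m)\mapsto(\theta',m')$ is a step of the machine.
If $n\in H$, then $b_n$ is the sum of these differences along the computation.
If $n\notin H$, consider the linear form which sends $x^me_\theta$ to $1$ if the machine runs forever from $(\theta,m)$, and to $0$ otherwise.
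It annihilates all the differences, but not $b_n$.
\end{proof}

\subsection{Three domains}
The space $V_0$ is not a submodule.
We shall recover its addition from the multiplication in a group of units.

Let $A_0=k[x,y,z]$.
We embed $k[x,z]$ into $k[t^{\pm1},z]$ by $x=t+t^{-1}$.
It is the fixed ring of the involution $\xi\mapsto\tilde\xi$ which inverts $t$.
Let $\Ga$ be the ring of all matrices
$$
\xi+\eta J=\begin{pmatrix}\xi&\eta\\ z(z+x)\tilde\eta&\tilde\xi\end{pmatrix},\qquad\xi,\eta\in k[t^{\pm1},z].
$$
One has $J\xi=\tilde\xi J$ and $J^2=z(z+x)$.
We define $\La_x=\Ga[y]$ with a central variable $y$, and we define $\La_y$ in the same way with the roles of $x$ and $y$ exchanged.
Further let $\La_0=A_0[J]/(J^2-z)=k[x,y,J]$.
These three $A_0$-algebras are free of finite rank, and in each of them $J^2\equiv0$ modulo $z$.

\begin{lemma}\label{domains}
\begin{enumerate}[\rm (a)]
\item The rings $\La_0,\La_x,\La_y$ have no zero divisors.
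One has $\La_0^\times=k^\times$ and $\La_x^\times=\Ga^\times$.
\item For every $f\in k[x]$ there is a unit of $\Ga$ congruent to $1+fJ$ modulo $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The product of $\xi+\eta J$ and $\tilde\xi-\eta J$, in either order, is the central element
$$
\xi\tilde\xi-z(z+x)\eta\tilde\eta.
$$
If non-zero, the first term has even order in $z$ and the second has odd order.
So the product vanishes only for $\xi=\eta=0$, and $\Ga$ has no zero divisors.
Hence the degree in $y$ is additive on $\Ga[y]$, which gives the claims on $\La_x$. The rest is clear.

(b) For $\xi=1+zt$ and $\eta=t^i$ with $i\in\Z$, the above product equals $1$.
This gives a unit congruent to $1+t^iJ$.
Modulo $z$ one has $(1+\eta J)(1+\eta'J)\equiv1+(\eta+\eta')J$, and $f$ is a sum of powers of $t$, since $k$ is a prime field.
\end{proof}

To obtain modules over $R$ we need a base ring generated by units.
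Set
$$
d_1=x+y,\qquad d_2=x+y+z,\qquad d_3=x+zy,\qquad d_4=x+zy+y,
$$
and let $A=A_0[(d_1d_2d_3d_4)^{-1}]$.
As $z=d_2-d_1$, $y=d_4-d_3$ and $x=d_1-y$, the $k$-algebra $A$ is generated by the $d_i^{\pm1}$.

\begin{lemma}\label{gauss}
Let $\La_*$ be one of $\La_0,\La_x,\La_y$.
Every unit of $A\otimes_{A_0}\La_*$ is the product of a unit of $\La_*$ and a Laurent monomial in $d_1,\dots,d_4$.
\end{lemma}

\begin{proof}
We first show that $\La_*/d_i\La_*$ has no zero divisors.
As $d_i$ is irreducible of degree one in $y$, the $k[x,z]$-algebra $A_0/(d_i)$ embeds into $k(x,z)$.
So $\La_x/d_i\La_x$ embeds into $k(x,z)\otimes_{k[x,z]}\Ga$, which has no zero divisors.
In the other two cases, the relation $d_i=0$ just eliminates the polynomial variable $x$.

Now write a unit and its inverse as Laurent monomials times elements $\ga,\ga'\in\La_*$ which are divisible by no $d_i$.
Then $\ga\ga'$ is a Laurent monomial which lies in $\La_*$ and is divisible by no $d_i$.
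So $\ga\ga'=1$, and likewise $\ga'\ga=1$.
\end{proof}

\subsection{Units}
For a basis vector $i\in I$ let $\La_i$ be $\La_0$, $\La_x$ or $\La_y$, according to its type, and set
$$
\La=\prod_{i\in I}A\otimes_{A_0}\La_i.
$$
For $f=(f_i)\in V$ we write $fJ$ for the element $(f_iJ)_{i\in I}$ of $\La$.
For $n\in\N\cup\{\infty\}$ let $P_n\subset\La$ be the $A$-submodule generated by
$$
1+b_nJ,\qquad WJ\qquad\text{and}\qquad z\La.
$$

\begin{proposition}\label{units}
Let $n\in\N$. There is a unit $\ga\in\La^\times$ with $P_\infty\ga=P_n$ if and only if $n\in H$.
\end{proposition}

\begin{proof}
Let $n\in H$.
By Lemma \ref{machine} there is $f\in V_0$ with $f-b_n\in W$, and by Lemma \ref{domains} there is a unit $\ga\equiv1+fJ$ modulo $z$.
Right multiplication by $\ga$ preserves $z\La$ and fixes $WJ$ modulo $z$.
So $P_\infty\ga$ is generated by $1+fJ$, $WJ$ and $z\La$, i.e., it equals $P_n$.

Conversely, let $P_\infty\ga=P_n$.
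As $1\in P_\infty$, we have $\ga\in P_n$.
Let
$$
\bar A=A/zA=k[x,y]\left[\frac1{x(x+y)}\right].
$$
Then $\ga\equiv a+(ab_n+w)J$ modulo $z$, for some $a\in\bar A$ and $w\in\bar AW\subset\bar A^I$.
By Lemma \ref{gauss}, the $i$-th component of $\ga$ is congruent to $\mu_i(\xi_i+\eta_iJ)$, where $\mu_i\in\bar A^\times$ and $\xi_i+\eta_iJ$ is the reduction of a unit of $\La_i$.
Thus
$$
a=\mu_i\xi_i,\qquad(ab_n+w)_i=\mu_i\eta_i.
$$
Let $i$ be of type $x$.
By Lemma \ref{domains}, the elements $\xi_i,\eta_i$ lie in $k[t^{\pm1}]$, and $\xi_i$ is a unit of this ring.
By the last equations they also lie in $\bar A$, so they are fixed by the involution.
Hence $\xi_i\in k^\times$ and $\eta_i\in k[x]$.
Likewise, for type $y$ we get $\xi_i\in k^\times$ and $\eta_i\in k[y]$, and for type $0$ we get $\xi_i\in k^\times$ and $\eta_i=0$.
It follows that $a$ is a unit and that
$$
f=b_n+a^{-1}w=(\eta_i/\xi_i)_{i\in I}
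$$
lies in $V_0$.
By Lemma \ref{machine} (a) we have $f-b_n\in V\cap\bar AW=W$, so $n\in H$ by part (b) of that lemma.
\end{proof}

\section{Gluing}
\subsection{Modules with operators}
\begin{definition}
A \e{module with operators} is a finitely generated torsion-free $A$-module $N$ together with $A$-linear endomorphisms $T_1,\dots,T_\ell$, where $T_1=0$ and $T_2=1$.
A \e{similarity} between two of them, with the same $\ell$, is a $k$-linear bijection $\psi:N\to N'$ with $\psi T_j=T'_j\psi$ for all $j$.
\end{definition}

Fix generators $\lambda_3,\dots,\lambda_{\ell-1}$ of the $k$-algebra $\La$ with $\lambda_3=1$.
For $n\in\N\cup\{\infty\}$ we equip $N_n=\La\oplus P_n$ with the operators $T_1=0$, $T_2=1$ and
$$
T_j(a,b)=(\lambda_ja,0)\quad\text{for }3\le j<\ell,\qquad T_\ell(a,b)=(b,0).
$$

\begin{lemma}\label{similar}
If $n\in H$, there is an $A$-linear similarity $N_\infty\to N_n$.
If $n\in\N$ is not in $H$, there is no similarity at all.
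\end{lemma}

\begin{proof}
If $\ga$ is a unit with $P_\infty\ga=P_n$, then $(a,b)\mapsto(a\ga,b\ga)$ is an $A$-linear similarity.
Conversely, a similarity restricts to a bijection of $\im T_3=\La$ which commutes with all left multiplications.
This bijection is right multiplication by a unit $\ga$.
As it respects the image of $T_\ell$, we get $P_\infty\ga=P_n$.
Now apply Proposition \ref{units}.
\end{proof}

\subsection{Rigidity}
From now on let $D\ge6$.
For $j=0,\dots,\ell$ define a surjective ring homomorphism $\ph_j:R\to A[\tau^{\pm1}]$ by
$$
(u_1,\dots,u_D)\ \mapsto\ (d_1,d_2,d_3,d_4,\ \tau,\ \tau^j,\ 1,\dots,1).
$$
Its kernel contains $u_6-u_5^j$ and
$$
h=u_4-u_1-(u_2-u_1)(u_4-u_3).
$$
Let $N$ be a module with operators, and let $E_j$ be $N[\tau^{\pm1}]$, viewed as an $R$-module via $\ph_j$.
Evaluation at $\tau=1$ maps each $E_j$ onto $N$, and the induced $R$-module structure on $N$ does not depend on $j$.

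\begin{definition}
The \e{glued module} of $N$ is the $R$-module
$$
M(N)=\Big\{(f_0,\dots,f_\ell)\in\bigoplus_{j=0}^\ell E_j:\ f_j(1)=f_1(1)-T_jf_0(1)\text{ for all }j\ge1\Big\}.
$$
\end{definition}

It is finitely generated and is annihilated by the coprime elements $h$ and $\prod_j(u_6-u_5^j)$.
So we can form a code of $M(N)$.
The charges in $E_j$ move along lines, whose direction depends on $j$.
The operators $T_j$ prescribe how charges with different directions fuse.

\begin{proposition}\label{rigid}
Let $N,N'$ be modules with $\ell$ operators and let $Q,Q'$ be the charge modules of codes of $M(N)$ and $M(N')$.
A controlled isomorphism $Q\to Q'$ induces a similarity $N\to N'$.
\end{proposition}

\begin{proof}
Write $M=M(N)$, so that $Q=M\oplus M^*$.
For $j=0,\dots,\ell$ let $G_j$ be the kernel of the projection $Q\to M\to E_j$, and let
$$
w_j=(0,0,-1,-1,\ 1,\ j,\ 0,\dots,0).
$$
We claim that
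\begin{equation}\label{eqG}
G_j=Q^{w_j}.
\end{equation}
The summand $M^*$ is annihilated by $\bar h$.
In $\bar h$, the monomial $u_1^{-1}$ has weight $0$ and all others have weight $1$.
The module $G_j\cap M$ is annihilated by $\prod_{i\ne j}(u_6-u_5^i)$.
The two monomials of a factor have the different weights $j$ and $i$, so the product has a unique monomial of least weight.
Lemma \ref{half} (b) now gives ``$\subset$''.

For the other inclusion note that $A_0$ is the polynomial ring in $d_1,d_2,y$, and that
$$
d_3=d_1+(d_2-d_1-1)y,\qquad d_4=d_1+(d_2-d_1)y.
$$
Give $d_1,d_2,y,\tau$ the degrees $0,0,1,-1$.
Then $v=-\deg$ is a valuation on the fraction field $L$ of $A[\tau^{\pm1}]$ with $v(\ph_j(u^g))=w_j\cdot g$.
As $N$ is torsion-free, $E_j$ embeds into a power of $L$.
So $E_j^{w_j}=0$ by Lemma \ref{half} (c), and part (a), applied to the projection, gives ``$\supset$''.

Next consider the surjection
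$$
\pi:Q\to M\to N\oplus N,\qquad(f_0,\dots,f_\ell)\mapsto(f_0(1),f_1(1)).
$$
Its kernel is $M^*\oplus\bigoplus_j(\tau-1)E_j$.
For an element of $M$ we have $f_2(1)=f_1(1)-f_0(1)$.
So if all components but one vanish, then $f_0(1)=f_1(1)=0$ and the remaining component vanishes at $\tau=1$.
This shows $\bigcap_{i\ne j}G_i=M^*\oplus(\tau-1)E_j$, and hence
$$
\ker\pi=\sum_j\ \bigcap_{i\ne j}G_i.
$$
Further we have
$$
\pi(G_0)=0\oplus N,\qquad\pi(G_j)=\{(a,T_ja):a\in N\}\quad\text{for }j\ge1.
$$

By (\ref{eqG}) and Lemma \ref{half} (a), a controlled isomorphism maps each $G_j$ onto $G'_j$.
It therefore induces a $k$-linear bijection $N\oplus N\to N'\oplus N'$ which maps $\pi(G_j)$ onto $\pi'(G'_j)$.
We conclude with the classical description of operators by subspaces \cite{Brenner}.
The cases $j=0,1$ show that the bijection is of the form $\psi\oplus\psi'$.
The case $j=2$ shows that $\psi=\psi'$, and the remaining cases show that $\psi T_j=T'_j\psi$.
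\end{proof}

\subsection{Proof of the theorem}\label{end}
\begin{proof}[Proof of Theorem \ref{main}]
For $n\in\N\cup\{\infty\}$ let $\CC_n$ be a code of $M_n=M(N_n)$.
We first note that it can be computed from $n$.
The module $M_n$ is a submodule of the fixed finitely presented $R$-module $\bigoplus_j(\La\oplus\La)[\tau^{\pm1}]$.
It is generated by the constant tuples $(a,-T_1a,\dots,-T_\ell a)$ and $(0,a,\dots,a)$ and the elements $(\tau-1)a\in E_j$, where $a$ runs through the explicit generators of the $A$-module $N_n$.
Syzygies over $R$ are computable by Gr\"obner bases, so we can compute $\partial_1$ and $\partial_2$.

If $n\in H$, the $A$-linear similarity of Lemma \ref{similar} induces an isomorphism of $R$-modules $M_\infty\cong M_n$.
By Lemma \ref{codeof} the two codes are circuit equivalent, which proves (a).

If $\CC_n$ and $\CC_\infty$ are quasi-locally equivalent, Theorem \ref{invariance} gives a controlled isomorphism of their charge modules.
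Proposition \ref{rigid} gives a similarity $N_\infty\to N_n$, so $n\in H$ by Lemma \ref{similar}.
This proves (b).
\end{proof}

\section{Closing remarks}
\subsection{Relations to classification theorems}\label{relation}
Charges form a module over the group ring of the translations \cite{Haah}, and this module was proposed as the fusion theory of a fracton phase in \cite{PH}.
The papers \cite{LW,Song,Fusion} describe classes of CSS codes in terms of such data.
Results of this kind are compatible with Theorem \ref{main}.
They translate the equivalence of codes into an algebraic problem, and the theorem says that for $D\ge6$ any effective translation which covers all codes leads to an undecidable one.

The stability of anyon sectors under quasi-local dynamics was proved in \cite{CNN}, for charges which are transportable.
Theorem \ref{invariance} is a counterpart for stabilizer codes, in which the charges may be immobile.

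\subsection{Open questions}
Our construction spends three dimensions on the ring $A$, one on the lines along which we glue, and two on the topological order condition.
\begin{enumerate}
\item Is the equivalence of codes decidable for $D=3$? What happens for $D=4$ and $D=5$?
\item Is it undecidable for codes in which no non-zero charge is fixed by a non-zero translation?
\item Does the theorem persist if the two lattices may be identified by an arbitrary quasi-isometry?
\end{enumerate}

\end{document}
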